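\documentclass[12pt]{article}
\usepackage{a4,amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lem}[thm]{LEMMA}
\newtheorem{prop}[thm]{PROPOSITION}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\infspec}{\operatorname{inf\,spec}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Tb}{T_{\rm b}}
\newcommand{\Tn}{T_{\rm n}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}
\title{\bf The constant in the $N^{5/3}$ law for charged bosons,
and the passage to the $N^{7/5}$ law}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the ground state energy, to leading order, of $N$ charged
bosons and neutralizing nuclei of mass ratio $M$, as $N$ and $M$ tend to
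infinity. There are three regions: $M\gg N^{2/3}$, $M\sim N^{2/3}$ and
$M\ll N^{2/3}$. Region 1 includes static nuclei. There we prove that the
energy divided by $N^{5/3}$ converges, and we express the limit through
the energy of classical jellium and a Gagliardo--Nirenberg constant.
This fixes the constant in the $N^{5/3}$ law of Dyson, Lenard and Lieb.
Region 2 is governed by a functional that contains the energy of quantum
jellium. In Region 3 the energy is an explicit multiple of
$M^{2/5}N^{7/5}$. The lower bounds rest on trading a negligible part of
the kinetic energy for a smoother interaction, as Baumgartner and
Seiringer did for bosonic atoms in strong magnetic fields.
\end{abstract}

\tableofcontents

\section{Introduction}

The binding energy of matter made of bosons grows faster than the number
of particles, at a rate that depends on whether the nuclei can move.
With static nuclei the rate is $N^{5/3}$. The lower bound on the energy
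is due to Dyson and Lenard \cite{DL67}, and the upper bound to Lieb
\cite{L79}; see also \cite[Chap.~7]{LS10}. With two species of equal
mass the rate is $N^{7/5}$ \cite{D67,CLY88}, and the coefficient
predicted by Dyson was confirmed in \cite{LS04,S06}. For static nuclei
we know only of bounds with different constants, which leave open even
the existence of a limit. What is the coefficient of $N^{5/3}$, and how
does one law turn into the other as the mass of the nuclei varies?

We consider the Hamiltonian
\begin{equation}\label{ham}
\underline H=-\sum_{i=1}^N\Delta_{x_i}-\frac1M\sum_{j=1}^K\Delta_{R_j}+V,
\qquad V=\sum_{a<b}\frac{q_aq_b}{|y_a-y_b|}.
\end{equation}
Here $y_a\in\R^3$ runs through all the $x_i$ and $R_j$. The light
particles at $x_i$ have charge $-1$, and the nuclei at $R_j$ have a
fixed charge $Z>0$. Both species are bosons. Unless stated otherwise the
system is neutral, $N=ZK$. Let $\underline E(N,M)=\infspec\underline H$.
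We allow $M=\infty$, which amounts to minimizing over the positions of
static nuclei. The infimum does not change if the symmetry requirements
are dropped \cite[Chap.~3]{LS10}, and we drop them from now on.

\bigskip
The limit $N,M\to\infty$ splits into {\bf three regions}, for the
following reason. A cloud of diameter $d$ has density $\rho\sim N/d^3$,
and each light particle in it has kinetic energy $d^{-2}$. Locally these
particles form a uniform background for the nuclei. Each nucleus then
gains the energy of a particle in jellium, which is of order
$\rho^{1/3}$ for $\rho\ll M^3$, and of order $(M\rho)^{1/4}$ for
$\rho\gg M^3$. Balancing the two energies gives $d\sim N^{-1/3}$ in the
first case and $d\sim(MN)^{-1/5}$ in the second. The cases meet at
$M\sim N^{2/3}$.

{\bf Scaling:} We put $L=N^{1/3}$ in Regions 1 and 2, and $L=(MN)^{1/5}$
in Region 3. Then $L^{-2}\underline H$ is unitarily equivalent to
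\begin{equation}\label{ham2}
H=L^2\Tb+h\Tn+V,\qquad h=L^2/M,
\end{equation}
with $\Tb=-\sum\Delta_{x_i}$ and $\Tn=-\sum\Delta_{R_j}$. Its ground
state energy $E=L^{-2}\underline E$ is of order $N$. In the new units
the cloud has diameter of order $L$ and density of order $n=N/L^3$. In
Regions 1 and 2 we have $n=1$ and $h=N^{2/3}/M$. In Region 3 we have
$h=n\to\infty$.

Let $e_h(\rho)$ be the ground state energy per volume of jellium, for
bosons of charge $Z$ and kinetic energy $-h\Delta$ in a background of
charge density $-\rho$. It is defined in Subsection \ref{sec:def}. The
three infima below run over $\rho\geq0$ with $\sqrt\rho\in H^1(\R^3)$
and $\int\rho\leq1$.

\bigskip
In {\bf Region 1} the nuclei are classical, and
$e_0(\rho)=-c_{\rm W}Z^{2/3}\rho^{4/3}$ with Wigner's constant
$c_{\rm W}$. We define
\begin{equation}\label{EW}
E^{\rm W}=\inf_\rho\int\left(|\nabla\sqrt\rho|^2
-c_{\rm W}Z^{2/3}\rho^{4/3}\right)
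=-\tfrac14\,c_{\rm W}^2\,c_{\rm GN}^2\,Z^{4/3},
\end{equation}
where $c_{\rm GN}$ is the best constant in
$\int|\varphi|^{8/3}\leq c_{\rm GN}\|\nabla\varphi\|_2\|\varphi\|_2^{5/3}$.

\begin{thm}[The energy in Region 1]\label{th1}
If $N\to\infty$ and $M/N^{2/3}\to\infty$, in particular if $M=\infty$,
then
\[
\lim\frac{\underline E(N,M)}{N^{5/3}}=E^{\rm W}.
\]
\end{thm}

It is known that $1.4442\leq c_{\rm W}\leq1.4508$, and the body-centered
cubic lattice is conjectured to give the exact value \cite{LN75,Le22}.
Our proof does not use this conjecture.

\bigskip
In {\bf Region 2} the motion of the nuclei contributes to the leading
order. We define
\[
E^{\rm J}(h)=\inf_\rho\int\left(|\nabla\sqrt\rho|^2+e_h(\rho)\right),
\]
so that $E^{\rm J}(0)=E^{\rm W}$.

\begin{thm}[The energy in Region 2]\label{th2}
If $N\to\infty$ and $N^{2/3}/M\to h_0\in(0,\infty)$, then
\[
\lim\frac{\underline E(N,M)}{N^{5/3}}=E^{\rm J}(h_0).
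\]
\end{thm}

\bigskip
In {\bf Region 3} the nuclei form a jellium of high density. Its energy
is given by Foldy's formula \cite{F61,LS01,S06}, with the constant
\begin{equation}\label{cF}
c_{\rm F}=\frac12\int_{\R^3}\left(p^2+\frac{4\pi}{p^2}
-\sqrt{p^4+8\pi}\right)\frac{dp}{(2\pi)^3}.
\end{equation}
We define
\[
E^{\rm F}=\inf_\rho\int\left(|\nabla\sqrt\rho|^2
-c_{\rm F}Z^{5/4}\rho^{5/4}\right).
\]

\begin{thm}[The energy in Region 3]\label{th3}
If $M\to\infty$ and $M/N^{2/3}\to0$, then
\[
\lim\frac{\underline E(N,M)}{M^{2/5}N^{7/5}}=E^{\rm F}.
\]
\end{thm}

Here $M$ may grow arbitrarily slowly. Up to passing to subsequences, the
three theorems cover every way in which $N$ and $M$ can tend to
infinity. We do not treat fixed finite $M$, where both species take part
in the pairing; the case $M=Z=1$ is the subject of \cite{LS04,S06}.

\bigskip
The main task is to show that correlations involving the light particles
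are negligible. The Lieb--Oxford inequality \cite{LO81} cannot do this.
Its error term, a multiple of $\int\rho^{4/3}$, is as large as the whole
energy in Regions 1 and 2, and larger in Region 3. Baumgartner and
Seiringer met the same obstacle for bosonic atoms in very strong
magnetic fields. Extending \cite{BSY00}, they overcame it with operator
inequalities of the form $\alpha p^2+V\geq V*w$, which smear the pair
interaction at the price of a vanishing fraction of the kinetic energy
\cite[Sect.~4.3]{BS01}. We carry this idea over to bosonic matter. Our
lower bounds combine three {\bf steps}:
\begin{enumerate}
\item[(i)] Borrowed kinetic energy turns the light particles into a
uniform background (Lemmas \ref{smear} and \ref{wavelet}).
\item[(ii)] The energy of the nuclei is bounded by a local function of
the density of this background.
\item[(iii)] The remaining kinetic energy yields the gradient term,
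through a comparison with one-particle Hamiltonians (Proposition
\ref{indep}).
\end{enumerate}
The jellium energy emerges in a related way in the dilute liquid drop
model \cite{FLS25}.

Section \ref{sec:jel} collects what we need about jellium. The upper
bounds are in Subsection \ref{sec:up}, and step (iii) is in Subsection
\ref{sec:ind}. The lower bound for Regions 1 and 2 follows in Subsection
\ref{sec:low12}, and that for Region 3 in Subsections \ref{sec:short}
and \ref{sec:low3}.

Positive constants $C$, $c$ may depend on $Z$ and on fixed auxiliary
functions. Constants $C'$ may also depend on the parameters that are
kept fixed as $N\to\infty$. Operator inequalities are meant as
inequalities for quadratic forms, and $\av{\cdot}$ denotes the
expectation in the state under consideration.

\section{Jellium theory}\label{sec:jel}

\subsection{Definitions and basic properties}\label{sec:def}

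We write $D[f,g]=\frac12\iint f(x)g(y)|x-y|^{-1}dx\,dy$ and
$D[f]=D[f,f]$. The Hamiltonian of $k$ nuclei in a ball $B$ with uniform
background is
\[
J_k(h,\rho,B)=-h\sum_{j=1}^k\Delta_{R_j}+\sum_{j<l}\frac{Z^2}{|R_j-R_l|}
-\sum_{j=1}^k\int_B\frac{Z\rho\,dy}{|R_j-y|}+D[\rho1_B].
\]
We use the {\bf thermodynamic limit} of Lieb and Narnhofer \cite{LN75}.
For fixed $h\geq0$ and $\rho>0$, with Dirichlet conditions and with
$\rho|B|=Zk$, the limit
\begin{equation}\label{tdl}
e_h(\rho)=\lim_{k\to\infty}|B|^{-1}\infspec J_k(h,\rho,B)
\end{equation}
exists, and $-C\rho^{4/3}\leq e_h(\rho)\leq0$.

By scaling, the expression under the limit equals
$\rho^{4/3}g_k(h\rho^{1/3})$, where $g_k$ is concave and nondecreasing.
For fixed $h$ the convergence is therefore locally uniform in $\rho>0$.
The function $g=\lim g_k$ is concave, nondecreasing and bounded, so
$0\leq ug'(u)\leq C$. This gives
\begin{equation}\label{lip}
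|e_h(s)-e_h(t)|\leq C(s+t)^{1/3}|s-t|,
\end{equation}
and also $0\leq e_h(\rho)-e_{(1-\delta)h}(\rho)\leq C\delta\rho^{4/3}$.
In particular $E^{\rm J}$ is finite, and continuous on $(0,\infty)$.

Fix a radial probability density $\zeta$ supported in the unit ball,
with $\sqrt\zeta$ smooth, and let $\zeta_s(x)=s^{-3}\zeta(x/s)$. By
Newton's theorem,
\begin{equation}\label{newton}
|x|^{-1}-|x|^{-1}*\zeta_s\ \text{ is nonnegative, vanishes for $|x|>s$,
and has integral $Cs^2$.}
\end{equation}
We also recall that, for a charge density $\tau$,
\begin{equation}\label{dual}
\Big(\int\varphi\,\tau\Big)^2\leq CD[\tau]\int|\nabla\varphi|^2.
\end{equation}

\subsection{Neumann conditions and non-neutral balls}

\begin{lem}[Lower bound for jellium in a ball]\label{neumann}
Let $h\geq0$, $\delta>0$, and let $I\subset(0,\infty)$ be compact. If
the radius $r$ of $B$ is large enough, then, with Neumann conditions,
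\[
J_k(h,\rho,B)\geq(e_h(\rho)-\delta)|B|
\qquad\text{for all $\rho\in I$ and all $k\geq0$.}
\]
\end{lem}

\begin{proof}
Constants may depend on $h$ and $I$. Since $e_h\leq0$, it suffices to
consider a normalized $\Psi\in H^1(B^k)$ with $\av{J_k}\leq0$. We turn
it into a trial state for \eqref{tdl}.

Let $\tau=Z\sum_j\zeta(\cdot-R_j)-\rho1_B$ and $Q=Zk-\rho|B|$. By
\eqref{newton} the potential energy is at least $D[\tau]-Ck$. Hence
$h\av{\Tn}+\av{D[\tau]}\leq Ck$. Inequality \eqref{dual}, with
$\varphi=1$ on the support of $\tau$, gives $Q^2\leq Crk$. So
$k\leq Cr^3$ and $|Q|\leq Cr^2$. Let $k_1$ be the expected number of
nuclei within distance $1$ of $\partial B$. We use \eqref{dual} again,
with $\varphi\geq0$ equal to $1$ within distance $2$ of $\partial B$ and
to $0$ beyond distance $3$. This gives $k_1\leq Cr^{5/2}$.

Next we displace each nucleus by an independent random vector $\xi_j$
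with density $\zeta_s$, $s<1$. Let $p=|\Psi|^2$, extended by zero, and
let $p_s=p*\zeta_s^{\otimes k}$. By \eqref{newton} the potential energy
rises by at most $Cs^2k$. To bound the kinetic energy, take a function
$0\leq\theta\leq1$ with $|\nabla\theta|\leq2$ that vanishes near
$\partial B$ and equals $1$ at depth at least $1$. Write
$p=\theta(R_j)p+(1-\theta(R_j))p$. In the first term let $\nabla_j$ act
on $\theta p$, and in the second on $\zeta_s$. This shows that
$\nabla_jp_s/p_s$ is the conditional expectation, given the displaced
positions, of
\[
\theta(R_j)\frac{\nabla_jp}{p}+\nabla\theta(R_j)
+(1-\theta(R_j))\frac{\nabla\zeta_s}{\zeta_s}(\xi_j).
\]
By Jensen's inequality,
$\int|\nabla\sqrt{p_s}|^2\leq(1+s^2)\av{\Tn}+Cs^{-4}k_1$. The energy of
$\sqrt{p_s}$ is thus at most $\av{J_k}+Cs^2r^3+Cs^{-4}r^{5/2}$.

Finally we restore neutrality. We extend the background to a concentric
ball $B'$ of radius $r'\in[r+2,r+C]$, chosen so that $\rho|B'|/Z-k$ is a
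nonnegative integer. This integer is at most $Cr^2$. We add that many
independent nuclei, with a smooth radial wave function in the shell
$r+1<|x|<r+2$. Their kinetic energy is at most $Cr^2$. Let $Q(t)$ and
$S(t)$ be the mean charge within radius $t$ of the old system and of
everything added. The Coulomb energy rises by at most
\[
\int_r^\infty\left(Q(t)S(t)+\tfrac12S(t)^2\right)\frac{dt}{t^2}
\leq Cr^{5/2}.
\]
Indeed $|S(t)|\leq Cr^2$ and $|Q(t)|\leq|Q|+Zk_1$ for $t\geq r$, while
$S(t)=-Q(t)$ for $t\geq r'$. We have obtained a neutral Dirichlet state
in $B'$. Now use \eqref{tdl}, choosing first $s$ small and then $r$
large.
\end{proof}

\section{The limit of many particles}

\subsection{Upper bounds}\label{sec:up}

Our trial states are products of states of several groups of particles.
The Coulomb energy of such a state is $D$ of the total mean charge, plus
the indirect energies of the groups. The indirect energy of a group is
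its Coulomb energy minus $D$ of its own mean charge. It is negative if
the group consists of independent, identically distributed particles.

Missing mass can be placed in a flat bump far away. In the variational
problems it is therefore enough to consider $\hat\rho=\varphi^2$ with
$\varphi\in C_c^\infty$ and $\int\hat\rho=1$.

\begin{lem}[Upper bound for Regions 1 and 2]\label{up12}
If $h\to h_0\in[0,\infty)$, then $\limsup E/N\leq E^{\rm J}(h_0)$.
\end{lem}

\begin{proof}
Let $\rho(x)=\hat\rho(x/L)$, and give each light particle the wave
function $\sqrt{\rho/N}$. For $\delta>0$ choose finitely many disjoint
closed cubes $\Omega_i$ and numbers
$0<\rho_i<\min_{\Omega_i}\hat\rho$, such that
\[
\sum_ie_{h_0}(\rho_i)|\Omega_i|\leq\int e_{h_0}(\hat\rho)+\delta.
\]
Let $r_*$ be large. By the usual ``Swiss cheese'' packing \cite{LL72},
for large $L$ we can fill a fraction $1-\delta$ of each cube $L\Omega_i$
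with balls $B$ that have the following properties. Their radii $r_B$
exceed $r_*$ and belong to a finite set independent of $L$. They remain
disjoint and inside $L\Omega_i$ when their radii are increased by $1$.
With $\rho_B=\rho_i$, the number $\rho_B|B|/Z$ is an integer.

In each ball we put a neutral Dirichlet state of nuclei, averaged over
rotations. We choose it with finite kinetic energy, and with jellium
energy at most $(e_{h_0}(\rho_B)+\delta)|B|$ for $h=h_0$. Only finitely
many different states are needed, so replacing $h_0$ by $h$ costs
$o(N)$. The remaining nuclei are independent, with density
\[
\tau=Z^{-1}\Big(\rho-\sum_B\rho_B\,1_B*\zeta\Big).
\]
Since $\tau$ is bounded away from zero on the cubes $L\Omega_i$, we have
$\int|\nabla\sqrt\tau|^2\leq C'(L+N/r_*)$, with $C'$ independent of
$r_*$.

Let $\tau_B$ be the mean charge of the nuclei in $B$ minus $\rho_B1_B$.
The total mean charge is $\sum_B(\tau_B+\tau_B')$, where
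$\tau_B'=\rho_B(1_B-1_B*\zeta)$. The summands are radial and neutral and
have disjoint supports, so they do not interact. By \eqref{newton} the
potential $\psi$ of $\tau_B'$ satisfies $0\leq\psi\leq\psi_0$, where
$\psi_0$ is its constant value at depth at least $1$ in $B$. Hence
\[
2D[\tau_B,\tau_B']=\int(\psi-\psi_0)\tau_B
\leq\rho_B\int_B(\psi_0-\psi)\leq C'r_B^2,\qquad
D[\tau_B']\leq C'r_B^2.
\]
The indirect energy of the nuclei in $B$, plus $D[\tau_B]$, is their
potential energy in jellium. Altogether
\[
\limsup\frac EN\leq\int\left(|\nabla\sqrt{\hat\rho}|^2
+e_{h_0}(\hat\rho)\right)+C\delta+\frac{C'}{r_*},
\]
with $C$ depending on $\hat\rho$. Let $r_*\to\infty$ and then
$\delta\to0$.
\end{proof}

\begin{lem}[Upper bound for Region 3]\label{up3}
In Region 3, $\limsup E/N\leq E^{\rm F}$.
\end{lem}

\begin{proof}
We use a pair state of the kind employed in \cite{D67,S06}. Take
$N'=\lfloor(1-\delta)N\rfloor$ independent light particles with total
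density $\rho(x)=N'L^{-3}\hat\rho(x/L)$. Divide space into cubes of side
$\ell$, and keep the cubes $\Omega$ on which $\rho\geq\delta n$. Let
$\rho_\Omega$ be the value of $\rho$ at the center. Let the $u_j$ be the
real normalized Dirichlet eigenfunctions of these cubes with wave
vectors $p\in(\pi/\ell)\mathbb N^3$, $|p|\leq P$. For each of them put
$t=np^2$ and $g=4\pi Z\rho_\Omega/p^2$. Choose $\gamma_j\geq0$ to attain
\begin{equation}\label{bog}
\min_{\gamma\geq0}\left\{t\gamma+g\left(\gamma-\sqrt{\gamma(1+\gamma)}
\right)\right\}=-\tfrac12\left(t+g-\sqrt{t^2+2tg}\right),
\end{equation}
and put $\alpha_j=-\sqrt{\gamma_j(1+\gamma_j)}$. Let $\gamma(x,y)$ and
$\alpha(x,y)$ be the kernels with these eigenvalues and with
eigenfunctions $u_j$. The $\gamma_j$ are bounded by $C'$, and so are
$\gamma(x,x)$ and its gradient. For large $n$ we may define
$\xi(x)=(\rho(x)/Z-\gamma(x,x))^{1/2}$.

For the nuclei we take the squeezed coherent state in Fock space with
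mean field $\xi$ and with truncated two-point functions $\gamma$ and
$\alpha$. The total mean charge vanishes. By Wick's theorem the energy
is at most
\begin{align*}
&L^2\int|\nabla\sqrt\rho|^2
+\sum_j\left(n\gamma_j\|\nabla u_j\|_2^2
+2Z^2(\gamma_j+\alpha_j)D[\xi u_j]\right)\\
&\qquad+n\int|\nabla\xi|^2
+\frac{Z^2}2\iint\frac{\gamma(x,y)^2+\alpha(x,y)^2}{|x-y|}\,dx\,dy.
\end{align*}
The second line is at most $C'(N/M+L^3)=o(N)$. On $\Omega$ we have
$Z\xi^2=\rho_\Omega(1+o(1))$, uniformly. Moreover
$2D[u_j]\geq4\pi/p^2$ by Jensen's inequality in Fourier space, and
$\gamma_j+\alpha_j\leq0$. Up to $o(N)$, the sum over $j$ is therefore
bounded by the sum of the right sides of \eqref{bog}. This is a Riemann
sum. As $N$, then $\ell$, then $P$ tend to infinity, and then
$\delta\to0$, its ratio to $N$ tends to
$-c_{\rm F}Z^{5/4}\int\hat\rho^{5/4}$.

It remains to fix the particle numbers. The number $K'$ of nuclei has
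mean $N'/Z\leq(1-\delta)K$ and variance at most $C'N$. The sectors with
$K'\leq K$ have energy at least $E$, since particles can be added at
infinity, and $E\leq0$. In the other sectors the energy is at least
$-C(N+K')$, by Proposition \ref{apriori} below. By Chebyshev's
inequality they contribute at least $-o(N)$. So $E$ is at most the trial
energy plus $o(N)$.
\end{proof}

\subsection{Reduction to one-particle problems}\label{sec:ind}

Let $\eta=\eta_r$ be the normalized indicator function of the ball $B_r$
of radius $r$ about the origin. For $X=(x_1,\dots,x_N)$ define the local
density
\[
\sigma=\sigma_r=\sum_i\eta(\cdot-x_i),\qquad
\sigma^{(i)}=\sigma-\eta(\cdot-x_i).
\]
As in \cite{Lev69}, we let each particle move in a potential made from
the positions of the others.

\begin{lem}[Moments of the local density]\label{moment}
$\int\sigma_r^{5/3}\leq C(N^{2/3}\Tb+N/r^2)$.
\end{lem}

\begin{proof}
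The left side equals $\sum_i(\eta*\sigma^{2/3})(x_i)$. This is at most
$\sum_iW_i(x_i)+N|B_r|^{-2/3}$, where $W_i=\eta*(\sigma^{(i)})^{2/3}$.
The function $W_i$ does not depend on $x_i$, and
$\|W_i\|_{3/2}\leq N^{2/3}$. Now apply Sobolev's inequality.
\end{proof}

\begin{prop}[The gradient term]\label{indep}
Let $r,\Lambda>0$. There are densities $\rho_X\geq0$ with
$\int\rho_X\leq N$, depending measurably on $X$, such that
\[
L^2\Tb\geq L^2\int|\nabla\sqrt{\rho_X}|^2
+\Lambda\|\sigma-\eta*\rho_X\|_2^2-\frac{2\Lambda N}{|B_r|}.
\]
\end{prop}

\begin{proof}
For $\sigma\in L^2(\R^3)$ minimize
$L^2\int|\nabla\sqrt\rho|^2+\frac\Lambda2\|\sigma-\eta*\rho\|_2^2$ over
$\rho\geq0$ with $\int\rho\leq N$. A minimizer $\rho_\sigma$ exists by
weak compactness of $\sqrt\rho$ in $H^1$. It is unique by strict
convexity, and hence weakly continuous in $\sigma$. Put
\[
W_\sigma=\Lambda(\sigma-\eta*\rho_\sigma),\qquad
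\lambda_\sigma=\infspec(-L^2\Delta-\eta*W_\sigma)\leq0.
\]
By convexity, $\rho_\sigma$ also minimizes
$L^2\int|\nabla\sqrt\rho|^2-\int(\eta*W_\sigma)\rho$ under the same
constraint. The minimum is $N\lambda_\sigma$, and so
\begin{equation}\label{lin}
N\lambda_\sigma+\int W_\sigma\sigma
=L^2\int|\nabla\sqrt{\rho_\sigma}|^2
+\Lambda\|\sigma-\eta*\rho_\sigma\|_2^2.
\end{equation}
Using each of $\rho_\sigma$, $\rho_\tau$ as a trial density in the
linearized problem of the other, we get
$\int(W_\sigma-W_\tau)\,\eta*(\rho_\sigma-\rho_\tau)\geq0$. It follows
that $\|W_\sigma-W_\tau\|_2\leq\Lambda\|\sigma-\tau\|_2$. For
$\tau=\sigma^{(i)}$ this gives
\[
\|\eta*W_\sigma-\eta*W_{\sigma^{(i)}}\|_\infty
\leq\Lambda\|\eta\|_2^2=\Lambda/|B_r|.
\]
Since $\sigma^{(i)}$ does not depend on $x_i$,
\[
-L^2\Delta_{x_i}\geq(\eta*W_{\sigma^{(i)}})(x_i)+\lambda_{\sigma^{(i)}}
\geq(\eta*W_\sigma)(x_i)+\lambda_\sigma-2\Lambda/|B_r|.
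\]
Sum over $i$ and use \eqref{lin}, with $\rho_X=\rho_\sigma$.
\end{proof}

\subsection{Lower bound for Regions 1 and 2}\label{sec:low12}

In this subsection the number $K$ of nuclei is arbitrary. We fix
$h'\geq0$ such that $h\geq h'$ for large $N$. In Region 1 we take
$h'=0$, and in Region 2 any $h'<h_0$. We write $e=e_{h'}$.

The {\bf localization into balls} starts from the formula of Fefferman
and de la Llave \cite{FL86},
\begin{equation}\label{fdl}
\frac1{|x-y|}=\frac1\pi\int1_B(x)1_B(y)\,d\mu(B),\qquad
d\mu=r^{-5}\,dr\,dz,
\end{equation}
where $B=B(z,r)$ runs through all balls. Let $w(s)=\frac43(s+s^3)$,
which is a probability density on $[0,1]$. We claim that for every
$\ell>0$
\begin{equation}\label{slide}
\frac1\pi\int_{r<\ell}1_B(x)1_B(y)\,d\mu
=\int_0^1w(s)\,ds\int\frac{dz}{|B_{s\ell}|}\,
\frac{1_{B(z,s\ell)}(x)1_{B(z,s\ell)}(y)}{|x-y|}.
\end{equation}
Two unit balls at distance $t\leq2$ overlap in the fraction
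$\chi(t)=1-\frac34t+\frac1{16}t^3$. With $t=|x-y|/\ell$, the claim
therefore reads
\[
\frac43\int_t^2\chi(u)\,du=\int_{t/2}^1w(s)\chi(t/s)\,ds.
\]
Both sides equal $1-\frac43t+\frac12t^2-\frac1{48}t^4$. The identity
\eqref{slide} takes the place of the sliding inequalities of
\cite{CLY88,GS95}.

Suppose that a ball contains $m$ light particles and $k$ nuclei. The sum
of $q_aq_b$ over ordered pairs in it is
\[
P=(Zk-m)^2-Z^2k-m=(Zk-m-Z/2)^2-Z^2/4-(Z+1)m,
\]
and $P\geq0$ if $km=0$. Hence
\begin{equation}\label{baxter}
P\geq-Cm\,1_{k\geq1},\qquad\text{and}\qquad
P\geq ck^2\quad\text{if $m\geq1$ and $k\geq Cm$.}
\end{equation}
In particular the balls with $r>\ell$ in \eqref{fdl} contribute at least
$-CN/\ell$ to $V$.

Let $G(m,r)$ be the ground state energy of $\alpha\Tb+h'\Tn+V$ for $m$
light particles in $B_r$ with Neumann conditions, minimized over the
number of nuclei. We distribute $\alpha\Tb+h'\Tn$ over the balls with
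the weights of \eqref{slide}. For each ball we fix which particles lie
in it. This gives
\begin{equation}\label{loc}
H\geq(L^2-\alpha)\Tb+\int_0^1w(s)\,ds\int\frac{dz}{|B_{s\ell}|}\,
G\big(|B_{s\ell}|\sigma_{s\ell}(z),s\ell\big)-\frac{CN}\ell.
\end{equation}
We shall take $\alpha=L$. This tends to infinity, but is a vanishing
fraction of $L^2$.

\begin{lem}[Smearing by borrowed kinetic energy]\label{smear}
Let $B$ be a ball and $\phi_B=|B|^{-1}1_B*|x|^{-1}$. For all
$y\in\R^3$, $q\in\R$ and $\alpha>0$, with Neumann conditions on $B$,
\[
-\alpha\Delta_x+\frac q{|x-y|}\geq q\,\phi_B(y)-\frac{Cq^2}\alpha.
\]
\end{lem}

\begin{proof}
Let $u$ be normalized in $L^2(B)$, and let $p=|u|^2-|B|^{-1}$. This
function has mean zero. By Poincar\'e's inequality it has a compactly
supported extension with $\int_{\R^3}|\nabla p|\leq C\int_B|\nabla p|$,
and by scaling $C$ does not depend on $B$. Hardy's inequality in $L^1$
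gives
\[
\int_B\frac{|p(x)|}{|x-y|}\,dx\leq C\int_B|\nabla p|
\leq2C\|\nabla u\|_2.
\]
Multiply by $|q|$ and complete the square.
\end{proof}

\begin{lem}[The energy in a ball]\label{ball}
If $\alpha\geq r$, then, with $\sigma=m/|B_r|$,
\begin{equation}\label{rough}
G(m,r)/|B_r|\geq-C\left(\sigma^{4/3}+r^2\sigma^{5/3}/\alpha\right).
\end{equation}
For every $\delta\in(0,1)$ there is an $r_\delta\geq\delta^{-2}$ with
the following property. If $\ell>r_\delta$ and $\alpha$ is large enough,
depending on $\delta$ and $\ell$, then
\begin{equation}\label{fine}
G(m,r)/|B_r|\geq e(\sigma)-\delta\left(\sigma+\sigma^{5/3}\right)
\qquad\text{for $r_\delta\leq r\leq\ell$ and all $m$.}
\end{equation}
\end{lem}

\begin{proof}
The case $m=0$ is trivial, so let $m\geq1$. Let $k$ be the number of
nuclei, and $d(x)$ the distance from $x$ to the nearest one. We insert
\eqref{baxter} into \eqref{fdl}, using its second part for the balls
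that contain $B_r$. The result is a version of Baxter's inequality
\cite{B80},
\[
V\geq-C\sum_i\frac1{d(x_i)}+\frac{ck^2}r\,1_{k\geq Cm}.
\]
For $k\geq1$ and $s>0$ we have
$\|d^{-1}1_{d<s}\|_{3/2}\leq Ck^{2/3}s$. Sobolev's inequality on $B_r$
then gives $d^{-1}\leq s^{-1}+Ck^{2/3}s(-\Delta+r^{-2})$. With
$s=\min\{rk^{-1/3},c\alpha k^{-2/3}\}$ we obtain
\[
\alpha\Tb+V\geq-Cm\Big(\frac{k^{1/3}}r+\frac{k^{2/3}}\alpha\Big)
+\frac{ck^2}r\,1_{k\geq Cm}.
\]
As $\alpha\geq r$, there is a constant $C_0$ such that the right side is
nonnegative for $k\geq C_0m$. For $k<C_0m$ it gives \eqref{rough}.

Since $e\leq0$, \eqref{rough} implies \eqref{fine} for large $\alpha$,
unless $\sigma$ lies in a compact set $I\subset(0,\infty)$ that depends
only on $\delta$. So let $\sigma\in I$ and $k<C_0m$. Each light particle
has fewer than $(C_0+1)m$ partners, and we divide its kinetic energy
equally among them. We apply Lemma \ref{smear} once to each pair formed
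by a light particle and a nucleus. To each pair of light particles we
apply it twice, using that $\phi_B$ is an average of Coulomb potentials.
Every light particle is thereby replaced by a uniform charge on $B_r$,
and
\[
\alpha\Tb+h'\Tn+V\geq J_k(h',\sigma,B_r)-\frac{3m}{5r}
-\frac{Cm^3}\alpha.
\]
The second term removes the self energies of these charges. Now apply
Lemma \ref{neumann}, and note that $m$ is bounded in terms of $\delta$
and $\ell$.
\end{proof}

\begin{lem}[Lower bound for Regions 1 and 2]\label{low12}
If $h\to h_0\in[0,\infty)$, then $\liminf E/N\geq E^{\rm J}(h_0)$,
uniformly in $K$.
\end{lem}

\begin{proof}
Take a state with $\av H\leq1$, and put $t=L^2\av{\Tb}$. Recall that
$L^2=N^{2/3}$. Lemma \ref{moment} and Schwarz's inequality give
\begin{equation}\label{mom2}
\av{\int\sigma_r^{5/3}}\leq C\Big(t+\frac N{r^2}\Big),\qquad
\av{\int\sigma_r^{4/3}}\leq C\Big(\sqrt{Nt}+\frac Nr\Big).
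\end{equation}
In \eqref{loc}, with $\alpha=L$, we use \eqref{fine} for
$s\ell\geq r_\delta$. For $r=s\ell<r_\delta$ the expectation of the
$z$-integral is at least $-C(N+t+N/r)$, by \eqref{rough}. Since
$w(s)\leq Cs$, we find for large $N$
\begin{equation}\label{low12a}
\av H\geq t+\int_{r_\delta/\ell}^1w(s)\av{\int e(\sigma_{s\ell})}ds
-C\Big(\delta+\frac{r_\delta^2}{\ell^2}+\frac1\ell+\frac1L\Big)(N+t).
\end{equation}
For small $\delta$ and large $\ell$, this and \eqref{mom2} imply
$t\leq CN$.

For $r\in[r_\delta,\ell]$ we apply Proposition \ref{indep} with
$\Lambda=r^{3/2}$. It gives
\[
L^2\av{\int|\nabla\sqrt{\rho_X}|^2}\leq t+CNr^{-3/2},\qquad
\av{\|\sigma_r-\eta*\rho_X\|_2^2}\leq CNr^{-3/2}.
\]
The right side of \eqref{lip} is at most $C(s+t)^{2/3}|s-t|^{2/3}$. By
H\"older's inequality,
\[
\int|e(\sigma_r)-e(\eta*\rho_X)|
\leq CN^{2/3}\|\sigma_r-\eta*\rho_X\|_2^{2/3}.
\]
By \eqref{lip} and the inequalities of H\"older and Sobolev,
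\[
\int|e(\eta*\rho_X)-e(\rho_X)|\leq CN^{1/3}r\|\nabla\rho_X\|_{3/2}
\leq CrL\int|\nabla\sqrt{\rho_X}|^2.
\]
By scaling,
$L^2\int|\nabla\sqrt{\rho_X}|^2+\int e(\rho_X)\geq NE^{\rm J}(h')$ for
every $X$. Therefore
\[
t+\av{\int e(\sigma_r)}\geq NE^{\rm J}(h')-CN(r^{-1/2}+\ell/L).
\]
We insert this into \eqref{low12a}, using $t\geq0$, $E^{\rm J}\leq0$ and
$r^{-1/2}\leq\delta$. Then we let $N\to\infty$, $\ell\to\infty$,
$\delta\to0$ and $h'\to h_0$, in this order.
\end{proof}

Lemmas \ref{up12} and \ref{low12} prove Theorems \ref{th1} and
\ref{th2}.

\begin{rem}
The energy does not increase with $K$, and the lower bound holds for
every $K$. Both theorems therefore remain true for any $K\geq N/Z$, and
for the energy minimized over $K$.
\end{rem}

\subsection{Removing the short range interaction}\label{sec:short}

We turn to Region 3, where $h=n\geq1$ and $L^2=Mn$. A unit ball now
contains about $n$ particles, and the error $m^3/\alpha$ in the proof of
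Lemma \ref{ball} is too large when $M$ grows slowly. We therefore borrow
kinetic energy for whole charge fluctuations instead of single pairs.

The {\bf decomposition of the interaction} uses functions of mean zero.
Let $\psi$ be real, radial, smooth and supported in the unit ball. Put
\[
v=\nabla\psi,\qquad f=\Delta\psi,\qquad
c_j=\int_0^\infty s^j\hat f(s)^2\,ds,
\]
where $\hat f(|p|)=\int f(x)e^{-ipx}dx$. We normalize $\psi$ by
$c_1=2\pi$. For $B=B(z,r)$ let $f_B(x)=f((x-z)/r)$ and
$v_B(x)=rv((x-z)/r)$, so that $f_B=\dv v_B$. Fourier transformation
gives $\int f_B(x)f_B(y)\,d\mu=\frac12|x-y|^{-1}$. Hence
\begin{equation}\label{wav}
V=\int(A^2-S)\,d\mu,\qquad A=\sum_aq_af_B(y_a),\qquad
S=\sum_aq_a^2f_B(y_a)^2.
\end{equation}
The integral of $|A^2-S|$ is at most $C\sum_{a<b}|y_a-y_b|^{-1}$.

Let $T_{a,B}$ be the form $\int1_B(y_a)|\nabla_a\Psi|^2$. Let $b$ be a
bounded vector field on configuration space that vanishes for
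$y_a\notin B$ and has bounded derivatives in $y_a$. Integration by parts
gives the familiar inequality
\begin{equation}\label{field}
\alpha T_{a,B}+\dv_ab\geq-|b|^2/\alpha.
\end{equation}
Here $B=\R^3$ is allowed.

\begin{lem}[Borrowing for one charge fluctuation]\label{wavelet}
Let $I$ be a set of particles, and let $m$ be the number of its members
that lie in $B=B(z,r)$. Let $A'$ and $S'$ be the contributions to $A$
and $S$ of the particles not in $I$. Put
$\beta=\min\{1,C_1r^2m/\alpha\}$, with a suitable constant $C_1$. Then
\[
\alpha\sum_{a\in I}T_{a,B}+A^2-S\geq(1-\beta)A'^2-S'-C\beta m.
\]
If $I$ contains all particles, the right side may be replaced by $0$
where $m\leq1$.
\end{lem}

\begin{proof}
For $a\in I$ the quantity $Y_a=A+A'-q_af_B(y_a)$ does not depend on
$y_a$, and
\[
P:=(A^2-S)-(A'^2-S')=\sum_{a\in I}\dv_a\big(q_aY_a\,v_B(y_a)\big).
\]
We use \eqref{field} with $b_a=(1-\beta/2)q_aY_av_B(y_a)$ where
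$\beta<1$, and with $b_a=0$ where $\beta=1$. This is allowed, because
$m$ does not change while $y_a$ moves in $B$. If $C_1$ is large enough,
then
\[
\sum_{a\in I}|b_a|^2/\alpha\leq\tfrac12\beta(A^2+A'^2+1).
\]
Where $\beta<1$, the resulting lower bound is
\[
A'^2-S'+\tfrac12\beta P-\tfrac12\beta(A^2+A'^2+1)
=(1-\beta)A'^2-S'-\tfrac12\beta(S-S'+1).
\]
Where $\beta=1$, it is $A^2-S\geq-S$. In both cases $S-S'\leq Cm$ gives
the claim. For the last statement, take $b_a=0$ also where $m\leq1$;
there $A^2=S$.
\end{proof}

Let $\nu=\sum_aq_a\delta_{y_a}$. Divide space into unit cubes $\Omega$,
and let $m_\Omega$ be the total number of particles in $\Omega$. We
write $\Omega^*$ for the concentric cube of side $3$. The errors will be
measured by
\[
\cT=L^2\Tb+n\Tn,\qquad
\cD=\int\frac{|\hat\nu(p)|^2}{p^2(1+p^2)}\,dp,\qquad
\cM=n^{-2/3}\sum_\Omega m_\Omega^{5/3}.
\]

\begin{lem}[The short range part]\label{short}
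Let $r_0\leq1/2$, and let $0\leq\vartheta(r)\leq1$ vanish for $r>r_0$.
Then
\[
\int\vartheta(r)(A^2-S)\,d\mu\geq-Cr_0^{1/6}(\cT+\cM+N+K).
\]
\end{lem}

\begin{proof}
Apply Lemma \ref{wavelet} to all particles, with $\alpha=nr^{3/2}$. The
kinetic energy used is at most
$Cr_0^{1/2}n(\Tb+\Tn)\leq Cr_0^{1/2}\cT$. For $m\geq2$ we have
$\beta\leq C(r^{1/2}(m-1)/n)^{1/3}$. The remaining error is therefore at
most
\[
Cn^{-1/3}\sum_aW_a(y_a),\qquad
W_a(x)=\int_0^{r_0}r^{-11/6}\,m_a(x,2r)^{1/3}\,dr.
\]
Here $m_a(x,s)$ counts the particles other than $a$ within distance $s$
of $x$. On a cube $\Omega$, Minkowski's inequality gives
$\|W_a\|_{L^3(\Omega)}\leq Cr_0^{1/6}m_{\Omega^*}^{1/3}$. By the
inequalities of H\"older and Sobolev, for a function $u$ of $y_a$,
\[
n^{-1/3}\int_\Omega W_a|u|^2\leq Cr_0^{1/6}\int_\Omega
\left(|\nabla u|^2+|u|^2+(m_{\Omega^*}/n)^{2/3}|u|^2\right).
\]
Sum over $\Omega$ and $a$, and use
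$\sum_\Omega m_\Omega(m_{\Omega^*}/n)^{2/3}\leq C\cM$.
\end{proof}

\begin{prop}[A priori bounds]\label{apriori}
In Region 3, for any number $K$ of nuclei and at most $N$ light
particles,
\[
H\geq c(\cT+\cD+\cM)-C(N+K).
\]
\end{prop}

\begin{proof}
We first bound $\cM$. By Lemma \ref{moment} with $r=2$, and since
$(N/n)^{2/3}=L^2$, the light particles contribute at most
$C(L^2\Tb+N)$. Let the $\chi_\Omega$ be translates of a smooth function,
with $1_\Omega\leq\chi_\Omega\leq1_{\Omega^*}$. We have
\begin{equation}\label{H2}
\Big|\int\Phi\,d\nu\Big|\leq C\cD^{1/2}\|\Phi\|_{H^2},
\end{equation}
and hence $\sum_\Omega(\int\chi_\Omega\,d\nu)^2\leq C\cD$. Let $k$ be
the number of nuclei in $\Omega$. Either $Zk$ is at most twice the
number of light particles in $\Omega^*$, or
$k^{5/3}\leq k^2\leq C(\int\chi_\Omega\,d\nu)^2$. Thus
\begin{equation}\label{Mbound}
\cM\leq C(\cT+\cD+N).
\end{equation}

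Now take $\vartheta=(1-r^2/r_0^2)_+$. Then
$\int(1-\vartheta)S\,d\mu\leq C(N+K)/r_0$. Also
$\int(1-\vartheta)A^2d\mu\geq c\cD$, with $c$ independent of $r_0$,
because
\[
\int_0^\infty\min\{1,r^2\}\,\hat f(|p|r)^2\,r\,dr
\geq\frac c{p^2(1+p^2)}.
\]
Combine these bounds with Lemma \ref{short} and \eqref{Mbound}, for a
small constant $r_0$.
\end{proof}

\subsection{Lower bound for Region 3}\label{sec:low3}

We consider the neutral system, in a state with $\av H\leq1$. By
Proposition \ref{apriori},
\begin{equation}\label{ap}
\av{\cT+\cD+\cM}\leq CN.
\end{equation}
Let $\rho=\rho_X$ be given by Proposition \ref{indep}, with
$r=n^{-1/24}$ and $\Lambda=n^{-1/4}$. Then
\begin{equation}\label{grad3}
L^2\av{\int|\nabla\sqrt\rho|^2}+n^{-1/4}\av{\|\sigma-\eta*\rho\|_2^2}
\leq L^2\av{\Tb}+CNn^{-1/8}\leq CN.
\end{equation}

\begin{lem}[The nuclei follow the density]\label{lln}
Let $\Phi$ be a function on $\R^3$ that may depend on all particle
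positions. Suppose that $\Phi$ and its derivatives up to second order
are bounded by $C'$ in $L^\infty$, and by $C'N/\sqrt n$ in $L^1$. Then
\[
\Big\langle\Big|Z\sum_j\Phi(R_j)-\int\rho\,\Phi\Big|\Big\rangle=o(N).
\]
\end{lem}

\begin{proof}
We have $\|\Phi\|_{H^2}^2\leq C'N/\sqrt n$. By \eqref{H2} and
\eqref{ap}, replacing $Z\sum_j\Phi(R_j)$ by $\sum_i\Phi(x_i)$ costs
$C'Nn^{-1/4}$. Replacing this by $\int\sigma\Phi$ costs $C'Nn^{-1/24}$.
Replacing $\sigma$ by $\eta*\rho$ costs $C'Nn^{-1/8}$, by \eqref{grad3}.
Replacing $\eta*\rho$ by $\rho$ costs $C'Nn^{-1/24}$.
\end{proof}

\begin{lem}[Lower bound for Region 3]\label{low3}
In Region 3, $\liminf E/N\geq E^{\rm F}$.
\end{lem}

\begin{proof}
Given $\varepsilon>0$, we choose $\psi$ such that
\begin{equation}\label{narrow}
(c_2/c_1)(c_{-3}/c_1)^{1/4}\leq1+\varepsilon.
\end{equation}
To do so, take $\hat\psi$ concentrated near a sphere, approximate $\psi$
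in the Schwartz space by a radial function of compact support, and
dilate. The left side of \eqref{narrow} is invariant under dilations.

Fix $r_0<1/2$ and $r_1,\Gamma>1$. In \eqref{wav}, the balls with $r<r_0$
contribute at least $-Cr_0^{1/6}N$ to $\av V$, by Lemma \ref{short} and
\eqref{ap}. Those with $r>r_1$ contribute at least $-CN/r_1$, because
$A^2\geq0$. From now on all integrals with respect to $\mu$ run over
$r_0\leq r\leq r_1$. If $m$ counts particles in $B$, then
\begin{equation}\label{counts}
\int m\,d\mu\leq C'N,\qquad n^{-2/3}\int m^{5/3}d\mu\leq C'\cM.
\end{equation}

{\bf Removal of the light particles.} Let $A'$ and $S'$ be the
contributions of the nuclei to $A$ and $S$. Put $A_0=\Gamma\sqrt n$ and
\[
U(t)=\frac{t^2}{1+t^2/A_0^2},\qquad F(t)=\frac t{(1+t^2/A_0^2)^2}.
\]
Apply Lemma \ref{wavelet} to the light particles, with
$\alpha=n\sqrt M$. The kinetic energy used is at most $C'M^{-1/2}\cT$.
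We have $(1-\beta)A'^2\geq U(A')-\beta A_0^2$, where
$\beta\leq\min\{1,C'm/(n\sqrt M)\}$. By \eqref{counts},
\[
\int\beta(m+A_0^2)\,d\mu\leq C'(M^{-1/3}\cM+M^{-1/2}N).
\]
Since $M\to\infty$, we obtain
\begin{equation}\label{step1}
\av H\geq L^2\av{\Tb}+\av{n\Tn+\int\big(U(A')-S'\big)\,d\mu}
-CN(r_0^{1/6}+r_1^{-1})-o(N).
\end{equation}

{\bf Use of the kinetic energy of the nuclei.} For $B=B(z,r)$ define
$\gamma$ and $\kappa\in(0,1]$ by
\[
\gamma=(1+\varepsilon)\,c_{-3}\,Z\rho(z)r^4/n,\qquad
1-\kappa=\gamma\kappa^2.
\]
They do not depend on the positions of the nuclei. We apply
\eqref{field} to the $j$-th nucleus, with $\alpha=n$ and
\[
b_j=Z\int\kappa\,F\big(A'-Zf_B(R_j)\big)\,v_B(R_j)\,d\mu.
\]
The argument of $F$ here does not depend on $R_j$. In what follows $U$,
$F$ and $F'$ are evaluated at $A'$. Taylor's formula and
$|F''|\leq C/A_0$ give
\begin{equation}\label{divb}
\Big|\sum_j\dv_jb_j-\int\kappa(A'F-S'F')\,d\mu\Big|\leq C'N/\sqrt n.
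\end{equation}

Let $b(x)=\int\kappa F\,v_B(x)\,d\mu$. Then $|b_j-Zb(R_j)|\leq C'$. The
field $b$ and its first two derivatives are bounded by $C'\sqrt n$,
because $|F|\leq A_0$. They are bounded in $L^1$ by $C'N$, because
$|F|\leq|A'|$. So Lemma \ref{lln} applies to $\Phi=|b|^2/n$, and
\[
\frac1n\Big\langle\sum_j|b_j|^2\Big\rangle
\leq\frac Zn\av{\int\rho|b|^2}+o(N).
\]
Now $\sqrt\rho\,b$ differs from $\int\sqrt{\rho(z)}\,\kappa F\,v_B\,d\mu$
by a function whose squared $L^2$ norm is at most
$C'n\int|\nabla\sqrt\rho|^2$. For a vector field $u$, Plancherel's
theorem gives
$\int r^{-4}|\int v_B\cdot u|^2d\mu\leq c_{-3}\|u\|_2^2$. By duality,
$\|\int g\,v_B\,d\mu\|_2^2\leq c_{-3}\int r^4g^2d\mu$ for any
coefficients $g(B)$. With \eqref{grad3} we conclude that
\begin{equation}\label{b2}
\frac1n\Big\langle\sum_j|b_j|^2\Big\rangle
\leq\av{\int\gamma\kappa^2F^2\,d\mu}+o(N).
\end{equation}

Put $y=U/A_0^2\in[0,1)$. Direct computation shows that $F^2\leq U$,
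$U-A'F=A_0^2y^2$ and $1-F'\leq6y$. Hence
\begin{align*}
U-S'-\kappa(A'F-S'F')-\gamma\kappa^2F^2
&\geq-(1-\kappa)S'+\kappa(A_0^2y^2-6S'y)\\
&\geq-(1-\kappa)S'-9S'(S'/A_0^2)^{2/3}.
\end{align*}
By \eqref{counts} the last term contributes at most
$C''\Gamma^{-4/3}N$, where $C''$ does not depend on $\Gamma$. From
\eqref{field}, \eqref{divb} and \eqref{b2} we get
\begin{equation}\label{step2}
\av{n\Tn+\int(U-S')\,d\mu}\geq-\av{\int(1-\kappa)S'\,d\mu}
-C''\Gamma^{-4/3}N-o(N).
\end{equation}

{\bf Evaluation of the main term.} Since
$1-\kappa\leq\min\{1,\gamma\}$, Lemma \ref{lln} applies to
$\Phi=\int(1-\kappa)f_B^2\,d\mu$. In $\int\rho\,\Phi$ we may replace
$\rho(x)$ by its value $\rho(z)$ at the center of $B$. This costs
$C'\av{\int|\nabla\rho|}\leq C'N/L$, by \eqref{grad3}. Write
$1-\kappa=\omega(\gamma)$, and note that $\int f^2=c_2/(2\pi^2)$. Then
\[
\av{\int(1-\kappa)S'\,d\mu}\leq\frac{Zc_2}{2\pi^2}
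\av{\int dz\,\rho(z)\int_0^\infty\omega(\gamma)\frac{dr}{r^2}}+o(N).
\]
Solving the equation for $\kappa$ shows that the integrand in \eqref{cF}
is $4\pi p^{-2}\omega(2\pi/p^4)$. Therefore
\[
\int_0^\infty\omega(sr^4)\frac{dr}{r^2}
=\pi c_{\rm F}\Big(\frac s{2\pi}\Big)^{1/4},\qquad s\geq0.
\]
With $c_1=2\pi$ and \eqref{narrow}, it follows that
\[
\av{\int(1-\kappa)S'\,d\mu}\leq(1+\varepsilon)^{5/4}c_{\rm F}Z^{5/4}
n^{-1/4}\av{\int\rho^{5/4}}+o(N).
\]

We combine this with \eqref{grad3}, \eqref{step1} and \eqref{step2}, and
substitute $\rho(x)=n\hat\rho(x/L)$, where $\int\hat\rho\leq1$. By
scaling, $E^{\rm F}$ is proportional to the $8/5$-th power of the
coefficient of $\rho^{5/4}$. Thus
\[
\liminf\frac EN\geq(1+\varepsilon)^2E^{\rm F}
-C(r_0^{1/6}+r_1^{-1})-C''\Gamma^{-4/3}.
\]
Let first $\Gamma\to\infty$, then $r_0\to0$ and $r_1\to\infty$, and
finally $\varepsilon\to0$.
\end{proof}

Lemmas \ref{up3} and \ref{low3} prove Theorem \ref{th3}.

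\begin{thebibliography}{CLY88}

\bibitem[B80]{B80} J.R. Baxter, {\it Inequalities for potentials of
particle systems}, Illinois J. Math. {\bf 24}, 645--652 (1980).

\bibitem[BS01]{BS01} B. Baumgartner, R. Seiringer, {\it Atoms with
bosonic ``electrons'' in strong magnetic fields}, Ann. Henri Poincar\'e
{\bf 2}, 41--76 (2001).

\bibitem[BSY00]{BSY00} B. Baumgartner, J.P. Solovej, J. Yngvason, {\it
Atoms in strong magnetic fields: The high field limit at fixed nuclear
charge}, Commun. Math. Phys. {\bf 212}, 703--724 (2000).

\bibitem[CLY88]{CLY88} J.G. Conlon, E.H. Lieb, H.-T. Yau, {\it The
$N^{7/5}$ law for charged bosons}, Commun. Math. Phys. {\bf 116},
417--448 (1988).

\bibitem[D67]{D67} F.J. Dyson, {\it Ground-state energy of a finite
system of charged particles}, J. Math. Phys. {\bf 8}, 1538--1545 (1967).

\bibitem[DL67]{DL67} F.J. Dyson, A. Lenard, {\it Stability of matter I},
J. Math. Phys. {\bf 8}, 423--434 (1967).

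\bibitem[F61]{F61} L.L. Foldy, {\it Charged boson gas}, Phys. Rev.
{\bf 124}, 649--651 (1961).

\bibitem[FL86]{FL86} C. Fefferman, R. de la Llave, {\it Relativistic
stability of matter I}, Rev. Mat. Iberoamericana {\bf 2}, 119--213
(1986).

\bibitem[FLS25]{FLS25} R.L. Frank, M. Lewin, R. Seiringer, {\it Liquid
drop model for nuclear matter in the low density limit},
arXiv:2507.14012.

\bibitem[GS95]{GS95} G.M. Graf, D. Schenker, {\it On the molecular limit
of Coulomb gases}, Commun. Math. Phys. {\bf 174}, 215--227 (1995).

\bibitem[L79]{L79} E.H. Lieb, {\it The $N^{5/3}$ law for bosons}, Phys.
Lett. A {\bf 70}, 71--73 (1979).

\bibitem[Le22]{Le22} M. Lewin, {\it Coulomb and Riesz gases: The known
and the unknown}, J. Math. Phys. {\bf 63}, 061101 (2022).

\bibitem[Lev69]{Lev69} J.-M. L\'evy-Leblond, {\it Nonsaturation of
gravitational forces}, J. Math. Phys. {\bf 10}, 806--812 (1969).

\bibitem[LL72]{LL72} E.H. Lieb, J.L. Lebowitz, {\it The constitution of
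matter: Existence of thermodynamics for systems composed of electrons
and nuclei}, Adv. Math. {\bf 9}, 316--398 (1972).

\bibitem[LN75]{LN75} E.H. Lieb, H. Narnhofer, {\it The thermodynamic
limit for jellium}, J. Stat. Phys. {\bf 12}, 291--310 (1975).

\bibitem[LO81]{LO81} E.H. Lieb, S. Oxford, {\it Improved lower bound on
the indirect Coulomb energy}, Int. J. Quantum Chem. {\bf 19}, 427--439
(1981).

\bibitem[LS01]{LS01} E.H. Lieb, J.P. Solovej, {\it Ground state energy
of the one-component charged Bose gas}, Commun. Math. Phys. {\bf 217},
127--163 (2001).

\bibitem[LS04]{LS04} E.H. Lieb, J.P. Solovej, {\it Ground state energy
of the two-component charged Bose gas}, Commun. Math. Phys. {\bf 252},
485--534 (2004).

\bibitem[LS10]{LS10} E.H. Lieb, R. Seiringer, {\it The Stability of
Matter in Quantum Mechanics}, Cambridge University Press (2010).

\bibitem[S06]{S06} J.P. Solovej, {\it Upper bounds to the ground state
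energies of the one- and two-component charged Bose gases}, Commun.
Math. Phys. {\bf 266}, 797--818 (2006).

\end{thebibliography}
\end{document}
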